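# Blocks of reductive $p$-adic groups over $\overline{\mathbb Z}[1/p]$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and main results

Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive $F$-group. For a commutative ring $\Lambda$, we write $\mathrm{Rep}_\Lambda(G)$ for the category of smooth $\Lambda[G]$-modules. A **block** of this category is an indecomposable direct factor. Bernstein [Ber84] showed that the blocks over $\mathbb C$ correspond to the inertial classes of supercuspidal representations of Levi subgroups. Over rings of integers, congruences merge these blocks. The ring
$$R=\overline{\mathbb Z}[1/p]\subseteq\mathbb C,$$
obtained from the algebraic integers by inverting $p$, records the congruences modulo all primes $\ell\neq p$ at once.

**Problem.** *Determine the blocks of $\mathrm{Rep}_R(G)$.*

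Dat and Lanard [DL22] studied the depth-zero subcategory, and proved that it is a block when $G$ is quasi-split and tamely ramified. Helm, Kurinczuk, Skodlerack and Stevens [HKSS24] solved the problem for inner forms of general linear groups, and for inner forms of classical groups when $p\ne2$. Their blocks are indexed by the endo-parameters of [BH96, KSS21]. Dat and Fintzen [DF26] solved it when $G$ is tamely ramified and $p$ does not divide the order of the absolute Weyl group. In positive depth these results rest on explicit constructions of types. They leave out, for instance, symplectic groups over $2$-adic fields, $E_8$ for $p\le7$, and most wildly ramified groups. We solve the problem for every $G$ and every $p$.

Part of our argument has an analogue for groups acting on trees. In [Sem23, Chapter 4], Semal abstracts an argument of Ol'shanskii [Ols77]. One considers a representation at the least depth where it has invariant vectors for a filtration by compact open subgroups. A factorisation property of these subgroups then shows that the subgroup occurring there is unique up to conjugacy, and Semal calls its class the seed of the representation. We borrow this term for a similar invariant of the Moy–Prasad filtration. Invariant vectors are replaced by a class of irreducible representations of the filtration subgroups, and the Iwahori factorisation is applied once at every jump.

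We need a few definitions. Let $\mathcal B$ be the reduced building of $G$, and let $G_{x,t}$ be the Moy–Prasad subgroups. For $X\le G$ put $X_{x,t}=X\cap G_{x,t}$. The unipotent radical of a parabolic subgroup $P$ is $U_P$. A Levi subgroup $L$ is **adapted** to $x\in\mathcal B$ if it contains a maximal split torus whose apartment contains $x$. In that case $x$ has an image $x_L$ in the reduced building of $L$.

Let $L$ be adapted to $x$ and let $t>0$. For each irreducible complex representation $\sigma$ of $L_{x,t}$, there is a unique irreducible representation $i_L(\sigma)$ of $G_{x,t}$ whose $(U_P)_{x,t}$-invariants are isomorphic to $\sigma$ for every $P$ with Levi factor $L$ (Section 3.1).

**Definition.** An irreducible representation $\rho$ of $G_{x,t}$, $t>0$, is:

1. **cuspidal** if it has no non-zero $(U_P)_{x,t}$-invariant vector for any proper parabolic subgroup $P$;
2. **cuspidally induced** if $\rho\simeq i_M(\mu)$ with $M$ adapted to $x$ and $\mu$ cuspidal relative to $M$;
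3. **standard** if, for all $t'\ge t$, the irreducible constituents of its restriction to $G_{x,t'}$ are cuspidally induced.

These notions also apply to $G_{x,t+}$ for $t\ge0$. A **standard pair** $(x,\rho)$ consists of a point $x$ and a standard representation $\rho$ of $G_{x,0+}$.

A **seed** is a triple $\theta=(M,o,\mu)$, where $M$ is a Levi subgroup, $o$ is a point of its reduced building, and $\mu$ is a standard cuspidal representation of $M_{o,0+}$. Let $\mathcal A_\theta$ be the affine space of those $z\in\mathcal B$ such that $M$ is adapted to $z$ and $z_M=o$. For $z\in\mathcal A_\theta$, let $\rho_z$ be the representation $i_M(\mu)$ of $G_{z,0+}$. We call $\theta$ a seed of $(z,\rho_z)$.

Finally, representations of two compact open subgroups are **linked** if their restrictions to the intersection have a common constituent.

**Theorem A.** *Every standard pair has a seed, which is unique up to conjugacy. Two standard pairs have conjugate seeds if and only if one is linked to a conjugate of the other. For every commutative $\mathbb Z[1/p,\mu_{p^\infty}]$-algebra $\Lambda$,*
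$$\mathrm{Rep}_\Lambda(G)=\prod_{[\theta]}\mathrm{Rep}^\theta_\Lambda(G).$$
*Here $[\theta]$ runs over the conjugacy classes of seeds, and $\mathrm{Rep}^\theta_\Lambda(G)$ consists of the modules generated by their $\rho_z$-isotypic components, $z\in\mathcal A_\theta$.*

Seeds thus play the role of endo-parameters for an arbitrary group. The factors in Theorem A can still be decomposable, and a finite group controls how they decompose.

Let $J_\theta$ be the largest compact subgroup of $M$ fixing $o$ and the class of $\mu$. For $z\in\mathcal A_\theta$ and $P$ with Levi factor $M$, let $A_P(z)$ be the stabiliser of the class of $\rho_z$ in $(U_P)_{z,0}$. Put
$$C_\theta=\{c\in J_\theta:\ [c,A_P(z)]\subseteq G_{z,0+}\text{ for all }z\text{ and }P\}.$$
This group contains $M_{o,0+}$ with finite index. A **block of $\theta$** is a primitive central idempotent of the $R$-algebra of $\mu$-isotypic functions on $C_\theta$. In other words, it is an $R$-block of the finite group $C_\theta/\ker\mu$ lying above $\mu$.

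**Theorem B.** *The category $\mathrm{Rep}_R(G)$ is the product of its blocks. The blocks are in canonical bijection with the $G$-conjugacy classes of pairs $(\theta,b)$, where $\theta$ is a seed and $b$ is a block of $\theta$.*

*An irreducible complex representation of $G$ lies in the block attached to $(\theta,b)$ if and only if it contains the representation $i_M(\tau)$ of $C_\theta G_{z,0+}$ for some $z\in\mathcal A_\theta$ and some irreducible representation $\tau$ of $C_\theta$ in $b$.*

*In particular, $\mathrm{Rep}^\theta_R(G)$ is a finite product of blocks, and it is a single block if $p\nmid[C_\theta:M_{o,0+}]$.*

**Remark.** As in Bernstein's theorem, the cuspidal data are characterised intrinsically and are not listed. Under their hypotheses, Dat and Fintzen also prove that each block is equivalent to a depth-zero block of another group. We do not extend that statement, and we do not relate seeds to Langlands parameters.

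### Structure of the paper

Section 2 collects the facts that we take from the literature. Section 3 shows that the parabolic subgroups for which a standard representation has invariant vectors behave like the facets of a building. Section 4 applies the Iwahori factorisation and proves Theorem A. Section 5 describes the stabiliser of a standard pair, and Section 6 proves Theorem B. An example is worked out in Section 7.

## 2. Preliminaries

Representations are smooth, and they are complex unless a ring is specified. We write ${}^gX=gXg^{-1}$. The stabiliser of $x\in\mathcal B$ is $G_x$, and $G_x^c$ is its largest compact subgroup.

Haar measures are normalised to give volume $1$ to some open pro-$p$ subgroup. Then $\mathcal H_\Lambda(X)$ is the convolution algebra of locally constant, compactly supported $\Lambda$-valued functions on $X$, and $\mathcal H=\mathcal H_{\mathbb C}$. Convolution is written as a product.

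For a closed pro-$p$ subgroup $X$, let $e_X$ be the averaging operator. If $X=X_1X_2$ for closed subgroups $X_i$, then $e_X=e_{X_1}e_{X_2}$. For an irreducible representation $\rho$ of a compact subgroup, $e_\rho$ is the isotypic projector. If $e_\rho e_{\rho'}\ne0$, then $\rho$ and $\rho'$ are linked.

Put $\Lambda_0=\mathbb Z[1/p,\mu_{p^\infty}]$. Irreducible representations of a pro-$p$ group $K$ are monomial, so $e_\rho\mathcal H_{\Lambda_0}(K)$ is a matrix algebra over the domain $\Lambda_0$. Hence
$$\text{each non-zero idempotent of }e_\rho\mathcal H_{\Lambda_0}(K)\text{ generates it as a two-sided ideal.}\tag{2.1}$$

### 2.1 The Moy–Prasad filtration

For a Levi subgroup $L$, let $\mathfrak a_L$ be the real span of the cocharacters of its split centre, modulo those of $G$. If $L$ is adapted to $x$, the points with the same image $x_L$ form the affine space $x+\mathfrak a_L$. For $t>0$, the groups $L_{x,t}$ are the Moy–Prasad subgroups of $L$ at $x_L$. The following facts are standard [BT72, §§6.4, 7.4], [MP94, MP96], [KP23, Chapter 13].

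**(F1)** The groups $G_{x,t}$, $t>0$, are open, pro-$p$, and form a basis of neighbourhoods of $1$. One has ${}^gG_{x,t}=G_{gx,t}$ and $[G_{x,0+},G_{x,t}]\subseteq G_{x,t+}$. The filtration is left continuous in $t$, with a discrete set of jumps. Given $\varepsilon>0$, every $y$ close enough to $x$ satisfies $G_{x,t+\varepsilon}\subseteq G_{y,t}\subseteq G_{x,t-\varepsilon}$ for $t>\varepsilon$, and every Levi subgroup adapted to $y$ is adapted to $x$.

**(F2)** Let $P=LU$ and $\bar P=L\bar U$ be opposite, and let $S\subseteq L$ be a maximal split torus whose apartment contains $x$. For $t>0$ one has $G_{x,t}=U_{x,t}L_{x,t}\bar U_{x,t}$. The abelian group $G_{x,t}/G_{x,t+}$ is the direct sum of the images of $Z_G(S)_{x,t}$ and of the groups $(U_a)_{x,t}$, where $a$ runs over the non-divisible roots. For $t\ge0$, the group $U_{x,t}$ is the product, in any order, of the $(U_a)_{x,t}$ that it contains. Also $U_{x,0}=U\cap G_x$.

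**(F3)** Let moreover $y=x+\lambda$ with $\lambda\in\mathfrak a_L$, and let $t\ge0$. If $\lambda$ is non-negative on the roots of $U$, then $U_{x,t}\subseteq U_{y,t}$ and $\bar U_{y,t}\subseteq\bar U_{x,t}$. If $\lambda$ is positive on them, then
$$U_{x,t}\subseteq U_{y,t+},\qquad \bar U_{y,t}\subseteq\bar U_{x,t+},\qquad U=\bigcup_{s>0}U_{x+s\lambda,0},$$
and for small $\varepsilon>0$ one has $U_{x+\varepsilon\lambda,t}=U_{x,t}$ and $\bar U_{x+\varepsilon\lambda,t}=\bar U_{x,t+}$. In the positive case we call $(P,\bar P)$ a **frame** for $(x,y)$. Any two points have a frame.

**(F4)** Every parabolic subgroup $P$ has a Levi factor adapted to $x$, unique up to $(U_P)_{x,0}$-conjugacy. For any parabolic subgroups $P,Q$, there is $\gamma\in G_{x,0+}$ such that $P\cap{}^\gamma Q$ contains a Levi subgroup adapted to $x$. The last assertion follows from the Bruhat decomposition of $G_{x,0}/G_{x,0+}$.

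### 2.2 Smooth representations

A **central idempotent** of $\mathrm{Rep}_R(G)$ is an idempotent endomorphism of its identity functor. The blocks correspond to the primitive ones. We use the following classical results [Ber84, Ren10].

**(S1)** A central idempotent $e$ acts on an irreducible complex representation by $0$ or $1$, and this scalar depends only on its inertial support.

**(S2)** Suppose that $V$ is irreducible, that $P$ has Levi factor $M$, and that the Jacquet module $V_{U_P}$ has an irreducible supercuspidal subquotient $\pi$. Then $V$ has inertial support $[M,\pi]$.

**(S3)** Let $\xi$ be an irreducible representation of an open subgroup that contains the centre and is compact modulo it. If no element outside this subgroup intertwines $\xi$, then the compactly induced representation is irreducible and supercuspidal.

**(S4)** The irreducible representations separate the elements of $\mathcal H(G)$.

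## 3. Standard representations

### 3.1 Harish-Chandra induction for compact open subgroups

The two lemmas of this subsection go back to Dat [Dat09, §2] and to Crisp, Meir and Onn [CMO19, §2]. We include their short proofs.

Let $P=LU$ and $\bar P=L\bar U$ be opposite. A compact open subgroup $K$ is **decomposed** if $K=(K\cap U)(K\cap L)(K\cap\bar U)$. For a representation $\rho$ of $K$ and any parabolic subgroup $Q$, put $\rho_Q=\rho^{K\cap U_Q}$. If $u\in U$ normalises $K$, it acts trivially on $(K\cap P)/(K\cap U)$. Therefore
$$({}^u\rho)_P\simeq\rho_P\quad\text{as representations of }K\cap L.\tag{3.1}$$

**Lemma 3.1.** *Let $K$ be decomposed.*

1. *For each irreducible representation $\sigma$ of $K\cap L$, there is a unique irreducible representation $i_L(\sigma)$ of $K$ with $i_L(\sigma)_P\simeq i_L(\sigma)_{\bar P}\simeq\sigma$. Every irreducible $\rho$ with $\rho_P\ne0$ and $\rho_{\bar P}\ne0$ is of this form.*
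2. *For $\rho=i_L(\sigma)$, the map $e_{K\cap U}:\rho_{\bar P}\to\rho_P$ is bijective.*
3. *If $K'\le K$ is decomposed and $\sigma'$ is a constituent of $\sigma|_{K'\cap L}$, then $i_L(\sigma')$ is a constituent of $i_L(\sigma)|_{K'}$.*

*Proof.* Since $K=(K\cap\bar P)(K\cap P)$, Mackey's formula gives
$$\mathrm{Hom}_K(\mathrm{Ind}_{K\cap P}^K\sigma,\mathrm{Ind}_{K\cap\bar P}^K\sigma')\simeq\mathrm{Hom}_{K\cap L}(\sigma,\sigma').$$
By Frobenius reciprocity, $\sum_\rho[\rho_P:\sigma]\,[\rho_{\bar P}:\sigma']$ equals $1$ if $\sigma\simeq\sigma'$ and $0$ otherwise. This proves (1).

The space $\rho_{\bar P}$ is stable under $K\cap\bar P$, so it generates $\rho$ under $K\cap U$. Hence $e_{K\cap U}\rho_{\bar P}=\rho_P$, which proves (2).

By (2), the operator $e_{K\cap U}e_{K\cap\bar U}e_{\sigma'}$ is non-zero on $i_L(\sigma)$. So is its factor $e_{K'\cap U}e_{K'\cap\bar U}e_{\sigma'}$. By (1), this factor kills every irreducible representation of $K'$ except $i_L(\sigma')$. This proves (3). ∎

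**Lemma 3.2.** *Let $L$ be adapted to $x$. Let $K$ be $G_{x,t}$ with $t>0$, or $DG_{x,0+}$ with $L_{x,0+}\le D\le L\cap G_x^c$. Then $\rho=i_L(\sigma)$ does not depend on $P$. For any $P_1,P_2$ with Levi factor $L$, the map $e_{K\cap U_{P_1}}:\rho_{P_2}\to\rho_{P_1}$ is bijective. For adapted $M\subseteq L$, inducing from $M_{x,t}$ to $L_{x,t}$ and then to $G_{x,t}$ gives $i_M$.*

*Proof.* By (F2), $K\cap U_{P_1}$ is the product of its intersections with $U$ and $\bar U$. Therefore
$$e_{K\cap U}\,e_{K\cap\bar U}=e_{K\cap U}\,e_{K\cap U_{P_1}}\,e_{K\cap\bar U}.$$
By Lemma 3.1(2), $e_{K\cap U_{P_1}}$ embeds $\rho_{\bar P}\simeq\sigma$ into $\rho_{P_1}$. The same holds for $\bar P_1$, and Lemma 3.1(1) gives the first two assertions. The last follows by taking invariants in two steps. ∎

### 3.2 The apartment property

Fix $x$ and $t>0$, and put $\Gamma=G_{x,0+}$, $K=G_{x,t}$ and $K_+=G_{x,t+}$. An **orbit** is a $\Gamma$-conjugacy class $\Omega$ of irreducible representations of $K$. The constituents of their restrictions to $K_+$ form an orbit $\Omega_+$. Put
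$$\mathcal P(\Omega)=\{P:\ \rho_P\ne0\text{ for some }\rho\in\Omega\}.$$
This set is stable under $\Gamma$ and is contained in $\mathcal P(\Omega_+)$.

We say that $L$ **splits** $\Omega$ if $L$ is adapted to $x$ and $\Omega$ contains some $i_L(\sigma)$. Every Levi subgroup containing $L$ then splits $\Omega$, and every parabolic subgroup containing $L$ lies in $\mathcal P(\Omega)$.

**Lemma 3.3.** *Let $P=LU$ and $\bar P=L\bar U$ be opposite, with $L$ adapted to $x$.*

1. *If $P,\bar P\in\mathcal P(\Omega)$, then $L$ splits $\Omega$. More precisely, if $\rho\in\Omega$ and $\rho_P\neq0$, then $\rho_P$ is irreducible and $\rho$ is $U_{x,0+}$-conjugate to $i_L(\rho_P)$.*
2. *If $L$ splits $\Omega$, $u\in U_{x,0}$ and $\bar P\in\mathcal P({}^u\Omega)$, then ${}^u\Omega=\Omega$.*
3. *If $i_L(\sigma)\in\Omega$, then $P$ is minimal in $\mathcal P(\Omega)$ if and only if $\sigma$ is cuspidal.*

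*Proof.* (1) Choose $\gamma\in\Gamma$ with $({}^\gamma\rho)_{\bar P}\ne0$. Write $\gamma=\bar pu$ with $\bar p\in\Gamma\cap\bar P$ and $u\in U_{x,0+}$. Then ${}^u\rho$ has non-zero invariants for both $P$ and $\bar P$. Apply Lemma 3.1(1) and (3.1).

(2) Let $\rho=i_L(\sigma)\in\Omega$. Then $({}^u\rho)_P\simeq\sigma$, so $i_L(\sigma)\in{}^u\Omega$ by (1).

(3) If $P$ is minimal, $\sigma$ is clearly cuspidal. Conversely, suppose that $({}^\gamma i_L(\sigma))_{P'}\ne0$ with $P'\subsetneq P$ and $\gamma\in\Gamma$. Write $\gamma=p\bar u$ with $p\in\Gamma\cap P$ and $\bar u\in\bar U_{x,0+}$. After conjugating $P'$ we may assume that $p=1$. The representation ${}^{\bar u}i_L(\sigma)$ has non-zero $P$-invariants, and its $\bar P$-invariants are $\sigma$. It is therefore $i_L(\sigma)$. Hence $\sigma_{P'\cap L}\ne0$, and $\sigma$ is not cuspidal. ∎

**Lemma 3.4.** *Suppose that $M$ splits $\Omega_+$ and that $P,Q\in\mathcal P(\Omega)$ contain $M$. Then $(P\cap Q)U_P\in\mathcal P(\Omega)$.*

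*Proof.* By Lemma 3.1(3), there is an orbit $\Omega_0$ above $\Omega_+$ that is split by $M$. The group $K/K_+$ is abelian and centralised by $\Gamma$. By Clifford theory, $\Omega=\Omega_0\otimes\chi$ for a character $\chi$ of $K/K_+$.

Decompose $K/K_+$ as in (F2), with $S\subseteq M$. Let $\chi_P$ be the character that agrees with $\chi$ on the summands coming from $U_P$ and is trivial on the others. We claim that $\Omega_0\otimes\chi_P=\Omega_0$.

Let $L\supseteq M$ be the Levi factor of $P$, let $\bar P$ be the corresponding opposite, and let $i_L(\sigma)\in\Omega_0$. Since $\chi^{-1}\chi_P$ is trivial on $K\cap U_P$, we have $P\in\mathcal P(\Omega_0\otimes\chi_P)$. Since $\chi_P$ is trivial on $K\cap\bar P$, the $\bar P$-invariants of $i_L(\sigma)\otimes\chi_P$ are $\sigma$. By Lemma 3.3(1), $i_L(\sigma)$ belongs to $\Omega_0\otimes\chi_P$. This proves the claim.

We may thus replace $\chi$ by $\chi\chi_P^{-1}$, and then do the same for $Q$. The resulting character is trivial on all the summands coming from $U_P$ or $U_Q$. It is therefore trivial on the intersection of $K$ with the unipotent radical of $(P\cap Q)U_P$. This parabolic subgroup contains $M$, so it lies in $\mathcal P(\Omega_0)$, and hence in $\mathcal P(\Omega)$. ∎

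The next theorem is modelled on the ascent of closed orbits from Levi subgroups in geometric invariant theory; compare [BHMR17].

**Theorem 3.5.** *Let $\Omega$ be the orbit of a standard representation, and let $P_1,P_2\in\mathcal P(\Omega)$. For some $\gamma\in\Gamma$, the group $P_1\cap{}^\gamma P_2$ contains a Levi subgroup that splits $\Omega$.*

*Proof.* For the trivial representation this is (F4). By descending induction over the jumps, we may assume the result for $\Omega_+$.

We first treat a pair $P,Q\in\mathcal P(\Omega)$ in which $P$ is minimal and has a Levi factor $L$ that splits $\Omega$. After conjugating $Q$ by $\Gamma$, there is $M\subseteq P\cap Q$ that splits $\Omega_+$. Lemma 3.4 and minimality give $(P\cap Q)U_P=P$. So the Levi factor $L'$ of $P$ containing $M$ lies in $Q$.

By (F4), $L'={}^uL$ with $u\in(U_P)_{x,0}$. Thus $L'$ splits $\Omega'={}^u\Omega$. Let $\bar Q$ be the opposite of $Q$ containing $L'$. By (F2), we can write
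$$u^{-1}=ab,\qquad a\in(U_P\cap Q)_{x,0},\quad b\in(U_P\cap U_{\bar Q})_{x,0}.$$
The group $Q$ belongs to $\mathcal P({}^{a^{-1}}\Omega)=\mathcal P({}^b\Omega')$. Lemma 3.3(2), applied to $\bar Q$, gives ${}^b\Omega'=\Omega'$. Hence $\Omega={}^a\Omega'$ is split by ${}^aL'$. This is a Levi factor of $P$, and it lies in $Q$.

We turn to the general case. As $\Omega$ is cuspidally induced, Lemma 3.3(3) provides a pair $(P,L)$ as above. Apply the first case with $Q=P_1$ and conjugate by $\Gamma$. We obtain $L_1\subseteq P_1$ that splits $\Omega$ and is a Levi factor of a minimal element of $\mathcal P(\Omega)$. By Lemma 3.3(3), every parabolic subgroup with Levi factor $L_1$ is minimal in $\mathcal P(\Omega)$. Choose one inside $P_1$, and apply the first case again with $Q=P_2$. ∎

**Corollary 3.6.**

1. *If $\Omega$ is the orbit of a standard representation, every $P\in\mathcal P(\Omega)$ has a Levi factor that splits $\Omega$.*
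2. *A representation $i_L(\sigma)$ of $G_{x,t}$ is standard if and only if $\sigma$ is standard relative to $L$.*

*Proof.* For (1), apply Theorem 3.5 with $P_1=P_2=P$.

For (2), Lemma 3.1(3) shows that $i_L$ is compatible with restriction to deeper levels. If $\sigma$ is standard, so is $i_L(\sigma)$, by Lemma 3.2. For the converse, it suffices to show that $\sigma$ is cuspidally induced whenever $\rho=i_L(\sigma)$ is standard.

Let $P,\bar P$ be opposite with Levi factor $L$. Choose $P'\subseteq P$ minimal with $\rho_{P'}\ne0$. Theorem 3.5 gives a Levi subgroup in $P'\cap{}^\gamma\bar P$ that splits the orbit of $\rho$. By (F2) we may take $\gamma\in(U_P)_{x,0+}\subseteq P'$, and then $\gamma=1$ after conjugating. Thus $P'$ has a Levi factor $M\subseteq L$ that splits the orbit.

By Lemma 3.3(1), $\rho={}^vi_M(\mu)$ with $v\in(U_{P'})_{x,0+}$ and $\mu=\rho_{P'}$. The choice of $P'$ makes $\mu$ cuspidal. Write $v=v_1v_2$ with $v_1\in(U_P)_{x,0+}$ and $v_2\in L_{x,0+}$. Taking $P$-invariants and using (3.1), we see that $\sigma$ is the $v_2$-conjugate of the representation $i_M(\mu)$ of $L_{x,t}$. ∎

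In particular, the standard pairs are exactly the pairs $(z,\rho_z)$ attached to seeds.

## 4. Proof of Theorem A

### 4.1 Existence of standard pairs

A smooth $\Lambda_0[G]$-module $V$ **contains** an irreducible representation $\rho$ of an open pro-$p$ subgroup if $e_\rho V\ne0$. It then contains all conjugates of $\rho$, and some irreducible representation above $\rho$ of any larger pro-$p$ subgroup. By (2.1), it also contains every constituent of the restriction of $\rho$ to an open subgroup.

The next proof minimises the depth, as in the construction of unrefined minimal $K$-types [MP94].

**Proposition 4.1.** *Every non-zero smooth $\Lambda_0[G]$-module $V$ contains a standard pair.*

*Proof.* Choose $r>0$ such that some $G_{y,r}$ fixes a non-zero vector. Let $\Sigma$ be the set of $t\in(0,r]$ such that, for some $y$, the module $V$ contains a standard representation of $G_{y,t}$ that is trivial on $G_{y,r+}$. Trivial representations are standard, so $r\in\Sigma$. By left continuity, $s=\inf\Sigma$ does not belong to $\Sigma$.

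*Step 1: for some $x$, the module $V$ contains a standard representation of $G_{x,s+}$ trivial on $G_{x,r+}$.*

Take $t_n\to s$ in $\Sigma$, with corresponding points $y_n$ and representations $\rho_n$. Since $G$ acts cocompactly on $\mathcal B$, we may assume that $y_n\to x$. The filtration at $x$ has finitely many terms between $G_{x,s+}$ and $G_{x,r+}$. Each of them equals $G_{x,t}$ for all $t$ in an open subinterval of $(s,\infty)$. For the last term we choose this interval inside $(r,\infty)$.

By (F1), for large $n$ each of these terms equals $G_{y_n,t}$, where $t>t_n$ is the midpoint of its interval. Moreover, the Levi subgroups adapted to $y_n$ are adapted to $x$. Any constituent of $\rho_n|_{G_{x,s+}}$ is then as required.

*Step 2: $s=0$.*

Suppose that $s>0$. Let $\Omega_+$ be the orbit found in Step 1. The module $V$ contains the members of some orbit $\Omega$ of representations of $G_{x,s}$ above $\Omega_+$. Let $P$ be minimal in $\mathcal P(\Omega)$. By Corollary 3.6(1), $P=LU$ where $L$ splits $\Omega_+$.

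By (F3), there is $y\in x+\mathfrak a_L$ with
$$G_{y,s}=U_{x,s}L_{x,s}\bar U_{x,s+}.$$
This group lies between $G_{x,s+}$ and $G_{x,s}$, so $G_{x,0+}$ normalises it. Choose $\rho\in\Omega$ and a constituent $\rho'$ of $\rho|_{G_{y,s}}$ with $\rho'_P\ne0$.

Some constituent of $\rho'|_{G_{x,s+}}$ has non-zero $P$-invariants. By Lemma 3.3(1), after conjugating by $U_{x,0+}$ we may assume that it also has non-zero $\bar U_{x,s+}$-invariants. Then $\rho'=i_L(\sigma)$ for some $\sigma\subseteq\rho_P$, and $\sigma$ is cuspidal by the minimality of $P$.

Let $\sigma_+$ be a constituent of $\sigma|_{L_{x,s+}}$. By Lemma 3.1(3), the representation $i_L(\sigma_+)$ of $G_{x,s+}$ lies in $\Omega_+$. So $\sigma_+$ is standard by Corollary 3.6(2), and hence so is $\sigma$. The same corollary, applied at $y$, shows that $\rho'$ is standard.

Finally, $\sigma$ is trivial on $L_{y,r+}=L_{x,r+}$. By Lemma 3.1(3), $\rho'$ has a non-zero vector fixed by the normal subgroup $G_{y,r+}$, and so it is trivial there. Thus $s\in\Sigma$, a contradiction. ∎

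### 4.2 Consequences of the Iwahori factorisation

We use the factorisation in the following form.

**Lemma 4.2.** *Let $K,K'$ be compact open subgroups. Suppose that $K'$ is decomposed with respect to $(P,\bar P)$, that $K'\cap\bar P\subseteq K$, and that $K\cap U\subseteq K'$. If irreducible representations $\rho$ of $K$ and $\rho'$ of $K'$ are linked, then every irreducible $(K'\cap L)$-submodule of $\rho'_P$ embeds into $\rho_P$.*

*Proof.* The hypotheses give the factorisation
$$K'=(K\cap K')(K'\cap U).$$
Hence any irreducible submodule $W\subseteq\rho'_P$ generates $\rho'$ under $K\cap K'$. A non-zero $(K\cap K')$-map $\rho'\to\rho$ is therefore injective on $W$. The image of $W$ is fixed by $K\cap U$. ∎

**Proposition 4.3.** *If two standard pairs $(x,\rho)$ and $(y,\rho')$ are linked, they have a common seed.*

*Proof.* We may assume that $x\ne y$. For $t>0$, let $\Omega_t$ and $\Omega'_t$ be the orbits formed by the constituents of $\rho|_{G_{x,t}}$ and $\rho'|_{G_{y,t}}$. We claim that, for each $t>0$, there is a frame for $(x,y)$ whose Levi subgroup splits both orbits.

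This is clear for large $t$. As there are finitely many jumps to cross, it suffices to pass from $t+$ to $t$. Let $(P,\bar P)$ be a frame whose Levi subgroup $L$ splits $\Omega_{t+}$ and $\Omega'_{t+}$.

Some $\tau\in\Omega_t$ is linked to some $\tau'\in\Omega'_{t+}$. By (F2), a $\bar U_{y,0+}$-conjugate of $\tau'$ has non-zero $P$-invariants. Since $\bar U_{y,0+}\subseteq G_{x,0+}$, we may conjugate both representations and assume that $\tau'_P\neq0$. By (F3), Lemma 4.2 applies to $K=G_{x,t}$ and $K'=G_{y,t+}$. It gives $P\in\mathcal P(\Omega_t)$. Symmetrically, $\bar P\in\mathcal P(\Omega'_t)$.

By Corollary 3.6(1) and (F4), there is $u\in U_{x,0}$ such that ${}^uL$ splits $\Omega_t$. Since $u\in G_x\cap G_{y,0+}$, conjugation by $u$ gives a new frame, for which $\bar P\in\mathcal P(\Omega'_t)$ still holds. So we may assume that $L$ splits $\Omega_t$. Next, there is $\bar u\in\bar U_{y,0}$ such that ${}^{\bar u}L$ splits $\Omega'_t$. Since $\bar u\in G_{x,0+}$, this Levi subgroup also splits $\Omega_t$. The claim follows.

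For small $t$, the two orbits are $\{\rho\}$ and $\{\rho'\}$. Thus $\rho=i_L(\sigma)$ and $\rho'=i_L(\sigma')$, with $x_L=y_L$. Lemma 4.2, applied to $G_{x,0+}$ and $G_{y,0+}$, gives $\sigma\simeq\sigma'$. This representation is standard, and any of its seeds is a seed of both pairs. ∎

### 4.3 Uniqueness of the seed

**Lemma 4.4.** *Let $(z,\rho)$ be a standard pair, and let $H$ be the stabiliser of $\rho$ in $G_z^c$. The seeds of $(z,\rho)$ are conjugate under $H$. If $(M,o,\mu)$ is one of them, $P$ has Levi factor $M$, and $A_P=U_P\cap H$, then*
$$H=G_{z,0+}\,A_P\,N_H(M)\,A_P.$$

*Proof.* Suppose that $u\in(U_P)_{z,0}$ and that ${}^uM$ splits $\{\rho\}$. Then $M$ splits $\{{}^{u^{-1}}\rho\}$, so $u\in H$ by Lemma 3.3(2). By (F4), the group $A_P$ is thus transitive on the Levi factors of $P$ that split $\{\rho\}$.

Let $M'$ be the Levi subgroup of another seed, and let $P'$ have Levi factor $M'$. Both $P$ and $P'$ are minimal in $\mathcal P(\{\rho\})$. Theorem 3.5 gives $\gamma\in G_{z,0+}$ and $M''\subseteq P\cap{}^\gamma P'$ that splits $\{\rho\}$. By minimality, $M''$ is a Levi factor of both groups. Hence
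$${}^aM=M''={}^{\gamma a'}M'\qquad\text{for some }a\in A_P,\ a'\in A_{P'}.$$
A seed of $(z,\rho)$ is determined by its Levi subgroup, which proves the first assertion. For the second, take $(M',P')=({}^hM,{}^hP)$ with $h\in H$. ∎

**Lemma 4.5.** *Let $\Lambda$ be a commutative $\Lambda_0$-algebra, and let $(\mathcal E_j)$ be a family of conjugation-stable sets of idempotents of $\mathcal H_\Lambda(G)$. Suppose that $\mathcal E_j\mathcal E_k=0$ for $j\ne k$. Suppose also that, for every standard pair $(x,\rho)$, the idempotent $e_\rho$ is a finite sum of elements of $\bigcup_j\mathcal E_j$. Then every smooth $\Lambda[G]$-module $V$ is functorially the direct sum of the submodules $V_j=\sum_{f\in\mathcal E_j}fV$.*

*Proof.* The modules $V/\sum_jV_j$ and $V_j\cap\sum_{k\ne j}V_k$ are killed by every element of every $\mathcal E_k$. They contain no standard pair, so they vanish by Proposition 4.1. ∎

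*Proof of Theorem A.* The first assertion follows from Corollary 3.6 and Lemma 4.4. By Proposition 4.3, linked pairs have conjugate seeds. Conversely, let $z,z'\in\mathcal A_\theta$. The group $G_{z,0+}\cap G_{z',0+}$ is decomposed, and its representation $i_M(\mu)$ occurs in both $\rho_z$ and $\rho_{z'}$ by Lemma 3.1(3). For the product decomposition, apply Lemma 4.5 to the idempotents $e_\rho$, grouped by the conjugacy class of their seed. ∎

## 5. The stabiliser of a standard pair

This section attaches a Steinberg representation to every standard pair.

### 5.1 Finite groups with a root group datum

Let $\Phi$ be the root system of a finite real reflection group, with roots viewed as half-lines. A **root group datum** for a group $X$ is a generating family $(X_\alpha)_{\alpha\in\Phi}$ of non-trivial subgroups with the following properties.

- For $\beta\ne\pm\alpha$, the commutator $[X_\alpha,X_\beta]$ lies in the group generated by the $X_\gamma$ with $\gamma$ strictly between $\alpha$ and $\beta$.
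- For $1\ne u\in X_\alpha$, some $m(u)\in X_{-\alpha}uX_{-\alpha}$ conjugates each $X_\beta$ to $X_{s_\alpha\beta}$.
- The group $X_+$ generated by the positive root groups contains no negative root group.

We use three published results.

**(R1)** ([AB08, Chapters 7–8], [CR09, §4].) Let $T$ be generated by the elements $m(u)^{-1}m(v)$, with $u,v$ in the same root group. Then $B=T\ltimes X_+$ and the group generated by all $m(u)$ form a BN-pair with the given Weyl group. In rank one, $X$ is $2$-transitive on the set $\Delta\simeq X/B$ of conjugates of $X_\alpha$. Each member of $\Delta$ acts simply transitively on the others, and $T$ is the stabiliser of the two points $X_{\pm\alpha}$.

**(R2)** ([Cur66].) If $X$ is finite, $\mathrm{Ind}_B^X1$ has an irreducible constituent $\mathrm{St}$ of degree $|X_+|$.

**(R3)** (Classification of finite split BN-pairs of rank one [HKS72, Shu72].) If $X$ is finite of rank one, its image in $\mathrm{Sym}(\Delta)$ is sharply $2$-transitive, or is $\mathrm{PSL}_2(q)$, $\mathrm{PSU}_3(q)$, $\mathrm{Sz}(q)$ or a group of Ree type in its usual action. In particular, the image of $T$ is cyclic of order prime to $|X_\alpha|$.

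**Lemma 5.1.** *Suppose that $X$ is finite and that its root groups are $p$-groups. Then $p\nmid|T|$, the group $X_+$ is a Sylow $p$-subgroup, and the character of $\mathrm{St}$ vanishes on non-trivial $p$-elements.*

*Proof.* Suppose first that the rank is one. The kernel $Z\le T$ of the action on $\Delta$ satisfies $[Z,X_{\pm\alpha}]\subseteq Z\cap X_{\pm\alpha}=1$, so it is central. By (R3), $T$ is abelian and its Sylow $p$-subgroup $Z_p$ lies in $Z$.

Consider the transfer $X\to Z_p$ of the projection $B\to Z_p$. On $Z_p$ it is the $|\Delta|$-th power map, which is bijective since $|\Delta|=|X_\alpha|+1$. An element $u\ne1$ of $X_\alpha$ has one fixed point on $\Delta$, and all its other cycles have length equal to its order. Its transfer is therefore trivial. The conjugates of $X_\alpha$ generate $X$, so $Z_p=1$.

In general, $T$ is generated by the corresponding subgroups of the rank-one groups $\langle X_\alpha,X_{-\alpha}\rangle$. These subgroups are normal in $T$, so $p\nmid|T|$. The Bruhat decomposition gives $[X:B]\equiv1\pmod p$, so $X_+$ is a Sylow subgroup. Thus $\mathrm{St}$ has $p$-defect zero, and its character vanishes on elements of order divisible by $p$. ∎

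### 5.2 The root groups of a standard pair

Fix a seed $\theta=(M,o,\mu)$ and a point $z\in\mathcal A_\theta$. Put $K=G_{z,0+}$, $\rho=\rho_z$ and $J=J_\theta$. Let $H$ be as in Lemma 4.4, so that $J=M\cap H$. In this subsection, $P$ and $Q$ denote parabolic subgroups with Levi factor $M$.

Let $\alpha$ run over the half-lines of $\mathfrak a_M^*$ spanned by restrictions of roots. Let $U_\alpha$ be the corresponding unipotent group, and let $M_\alpha$ be the Levi subgroup generated by $M$ and $U_{\pm\alpha}$. Put
$$A_\alpha=U_\alpha\cap H,\qquad \mathsf U_\alpha=A_\alpha K/K,\qquad \mathsf U_P=A_PK/K,\qquad\mathsf T=JK/K,$$
and let $\Phi_z=\{\alpha:\mathsf U_\alpha\ne1\}$. Let $H^+$ be generated by $K$ and all the $A_P$, and put $\mathsf H^+=H^+/K$.

The condition $\alpha\in\Phi_z$ forces $(U_\alpha)_{z,0}\ne(U_\alpha)_{z,0+}$. This confines $z$ to a locally finite family of hyperplanes of $\mathcal A_\theta$ parallel to $\ker\alpha$, which we call **walls**. By Lemma 3.2, $A_\alpha$ can be computed inside $M_\alpha$. Hence $A_\alpha$ and $A_\alpha\cap K$ do not change when $z$ is translated along $\ker\alpha$.

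**Lemma 5.2.** *The group $A_P$ is generated by the $A_\alpha$ with $U_\alpha\subseteq U_P$. The family $(\mathsf U_\alpha)_{\alpha\in\Phi_z}$ is a root group datum for $\mathsf H^+$, whose elements $m(u)$ are represented in $N_H(M)$.*

*Proof.* Let $\Psi$ be the set of half-lines of $U_P$ that lie in some convex cone, and let $U_\Psi$ be the corresponding group. We show by induction on $|\Psi|$ that $U_\Psi\cap H$ is generated by the $A_\alpha$, $\alpha\in\Psi$.

If $|\Psi|\ge2$, choose $Q$ so that $U_Q$ and $U_{\bar Q}$ each contain part of $\Psi$. By (F2), any $u\in U_\Psi\cap H$ is a product $u_1u_2$ with $u_1\in(U_\Psi\cap U_Q)_{z,0}$ and $u_2\in(U_\Psi\cap U_{\bar Q})_{z,0}$. The representation ${}^{u_2}\rho\simeq{}^{u_1^{-1}}\rho$ has non-zero $Q$-invariants. By Lemma 3.3(2), $u_2\in H$, and hence $u_1\in H$. This completes the induction. It proves the first assertion, and also the commutator axiom, which holds for the groups $U_\alpha$.

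Let $u\in A_\alpha\setminus K$. Lemma 4.4, applied in $M_\alpha$, gives $u=ka_1na_2$ with $k\in K\cap M_\alpha$, $a_i\in A_{-\alpha}$ and $n\in N_H(M)\cap M_\alpha$. If $n\in M$, then $u\in(U_\alpha\cap K)MU_{-\alpha}$, which forces $u\in K$. So $n\notin M$.

Thus $n$ acts on $\mathfrak a_M$ as a non-trivial isometry fixing $\ker\alpha$, that is, as the reflection $s_\alpha$. It conjugates each $\mathsf U_\beta$ to $\mathsf U_{s_\alpha\beta}$. Hence $\Phi_z$ is a root system and the second axiom holds. The third follows from $U_{\bar P}\cap KP\subseteq K$. ∎

**Proposition 5.3.** *The representation $\rho$ has a unique extension $\kappa$ to $H^+$ such that each $A_P$ acts trivially on $\rho_P$.*

*Proof.* Let $a\in A_P$. An operator implementing conjugation by $a$ on $\rho$ preserves $\rho_P$ and commutes there with $M_{o,0+}$. By Schur's lemma, exactly one such operator $\kappa_P(a)$ is the identity on $\rho_P$. This defines an extension $\kappa_P$ of $\rho$ to the pro-$p$ group $A_PK$, and it proves uniqueness.

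If $a\in A_P\cap A_Q$, then $\kappa_P(a)$ commutes with $e_{K\cap U_Q}$. This operator maps $\rho_P$ onto $\rho_Q$ by Lemma 3.2. Hence $\kappa_P(a)=\kappa_Q(a)$.

Consider the group of pairs $(h,Y)$, where $h\in H$, the operator $Y$ implements conjugation by $h$ on $\rho$, and $\det Y\in\mu_{p^\infty}$. Divide it by the graph of $\rho$. As $\dim\rho$ is a power of $p$, the result is a central extension of $H/K$ by $\mu_{p^\infty}$.

The maps $\kappa_P$ give compatible lifts of the groups $\mathsf U_\alpha$ to this extension. By their characterisation, these lifts are permuted by the elements above $N_H(M)$. They therefore form a root group datum for the finite group $X$ that they generate.

The kernel of $X\to\mathsf H^+$ is a central $p$-group. It lies in the Sylow subgroup $X_+$, by Lemma 5.1. Since $X_+$ is the lift of some $\mathsf U_P$, the kernel is trivial. The resulting splitting over $\mathsf H^+$ defines $\kappa$. ∎

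Every $\rho$-isotypic representation of $H^+$ is now of the form $\kappa\otimes E$, for a representation $E$ of $\mathsf H^+$. On this space,
$$e_{A_P}=e_{K\cap U_P}\otimes e_{\mathsf U_P}.\tag{5.1}$$

## 6. The bijective correspondence

We keep the notation of Section 5.2, and write $N_\theta$ for the stabiliser of $\theta$ in $G$. This group normalises $J$ and $C_\theta$. We shall identify the central idempotents of $\mathrm{Rep}_R^\theta(G)$ with the $N_\theta$-invariant idempotents of $e_\mu\mathcal H_R(C_\theta)$.

### 6.1 The idempotent induced on the seed

The next lemma is a wall-crossing argument of the kind used in depth zero [MP96]. Its rank-one step is the argument of Howlett and Lehrer [HL94].

**Lemma 6.1.** *Let $P=MU$, and let $V$ be a representation of $G$. The projection $V\to V_U$ is injective on $e_\rho e_{A_P}V$.*

*Proof.* If $y\in\mathcal A_\theta$ and $v'$ is $\rho_y$-isotypic, then
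$$e_{\rho_y}e_{U_{y,0}}v'=[U_{y,0}:A_P(y)]^{-1}e_{A_P(y)}v'.\tag{6.1}$$
Indeed, the elements outside $A_P(y)$ move $v'$ to other isotypic components.

Let $0\neq v\in e_\rho e_{A_P}V$. By Lemma 3.1(2), $v=e_{U_{z,0+}}w$ for a $\mu$-isotypic vector $w$ fixed by $\bar U_{z,0+}$. By (6.1), $e_{U_{z,0}}w\ne0$. Choose $\lambda\in\mathfrak a_M$, positive on the roots of $U$, such that no point $z+s\lambda$ with $s>0$ lies on two walls.

Suppose that $v$ maps to $0$ in $V_U$. By (F3), there is a smallest $s>0$ such that $y=z+s\lambda$ satisfies $e_{U_{y,0}}w=0$. Again by (F3), $e_{U_{y,0+}}w\ne0$ and $\bar U_{y,0}$ fixes $w$.

Put $w'=e_{\rho_y}w$. Lemma 3.1(1) gives $e_{U_{y,0+}}w=e_{U_{y,0+}}w'$. Hence $w'$ is non-zero and fixed by $A_{\bar P}(y)$, and $e_{A_P(y)}w'=0$ by (6.1).

By (5.1) and Lemma 3.1(2), this is impossible if $e_{\mathsf U_P}$ is injective on $E^{\mathsf U_{\bar P}}$ for every representation $E$ of the group $\mathsf H^+$ at $y$. That injectivity is obvious when $\Phi_y$ is empty.

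Otherwise $\mathsf U_P=\mathsf U_\alpha$ and $\mathsf U_{\bar P}=\mathsf U_{-\alpha}$. Let $\xi\in E^{\mathsf U_{-\alpha}}$ with $e_{\mathsf U_\alpha}\xi=0$. For $1\ne u\in\mathsf U_\alpha$, the group $u^{-1}\mathsf U_{-\alpha}u$ is $\mathsf U_{-\alpha}$-conjugate to $\mathsf U_\alpha$, by (R1). Hence $e_{\mathsf U_{-\alpha}}u\xi=0$. It follows that
$$0=e_{\mathsf U_{-\alpha}}e_{\mathsf U_\alpha}\xi=|\mathsf U_\alpha|^{-1}\xi.\qquad∎$$

Let $\tilde J=M\cap N_\theta$. By Proposition 4.3, applied in $M$, no element of $M\setminus\tilde J$ intertwines the cuspidal representation $\mu$. By (S3), the irreducible representations of $M$ containing $\mu$ are supercuspidal and induced from $\tilde J$.

Let $\tau$ be an irreducible representation of $J$ above $\mu$. The group $\tilde J/J$ embeds in the free abelian quotient of $M$ by the subgroup generated by its compact subgroups. So two irreducible representations of $\tilde J$ above $\tau$ differ by the restriction of an unramified character of $M$. The irreducible representations of $M$ containing $\tau$ therefore determine a single inertial class $\mathfrak s(\tau)$ for $G$.

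For a central idempotent $e$ of $\mathrm{Rep}_R^\theta(G)$, define
$$b(e)=\sum_{\tau:\ e=1\text{ on }\mathfrak s(\tau)}e_\tau\ \in\ e_\mu\mathcal H(J).$$
This makes sense by (S1). The element $b(e)$ is an $N_\theta$-invariant idempotent, and $e\mapsto b(e)$ preserves products and orthogonal sums.

**Proposition 6.2.** *For all $z\in\mathcal A_\theta$ and all $P$ with Levi factor $M$,*
$$e\,e_\rho\,e_{A_P}=b(e)\,e_\rho\,e_{A_P}.\tag{6.2}$$
*These identities determine $b(e)$, and $b(e)$ takes values in $R$.*

*Proof.* Let $V$ be irreducible. The space $e_\rho e_{A_P}V$ is stable under $J$ and is $\mu$-isotypic. If it contains $\tau$, then so does $V_{U_P}$, by Lemma 6.1. By (S2), $V$ then has inertial support $\mathfrak s(\tau)$. So $e$ and $b(e)$ agree on this space, and (6.2) follows from (S4).

Take $z$ on no wall, so that $A_P=K\cap U_P$. The restriction of the function $e_\rho e_{A_P}$ to $M_{o,0+}$ is $m\mapsto\frac{\dim\rho}{\mathrm{vol}K}\,\mathrm{tr}\,\mu(m^{-1})$. This is a power of $p$ times $e_\mu$. The restriction of the right side of (6.2) to $J$ is therefore a power of $p$ times $b(e)$. The left side takes values in $R$. ∎

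### 6.2 Supports of idempotents

We adapt to Hecke algebras the classical count of cyclically permuted tuples, used for idempotents of modular group algebras [Pas77].

**Lemma 6.3.** *Let $X$ be $G$ or a compact subgroup of $G$, and let $\phi\in\mathcal H_R(X)$ be an idempotent. Let $g\in X$ lie in a compact subgroup, and suppose that $\phi$ is invariant under conjugation by $g$. If $\phi(g)\ne0$, then $\overline{\langle g\rangle}$ is a pro-$p$ group.*

*Proof.* Suppose not. Then, for some prime $\ell\ne p$, we can write $g=su$ in $\overline{\langle g\rangle}$, where $s\ne1$ has order a power of $\ell$ and $u$ has pro-order prime to $\ell$.

The orders of the $\ell$-elements of $G$ are bounded by some $\ell^c$. Indeed, every finite $\ell$-subgroup embeds in some $G_x^c/G_{x,0+}$, and these groups have bounded order.

Let $N=\ell^n$ with $n>c$. Choose $v\in\overline{\langle u\rangle}$ with $v^N=u$, and put $\psi(y)=\phi(yv)$. Since $\phi$ is an idempotent commuting with $v$,
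$$\phi(g)=\psi^{*N}(s)=\int_{y_1\cdots y_N=s}\psi(y_1)\cdots\psi(y_N)\,dy_1\cdots dy_{N-1}.$$
Consider the map
$$\omega(y_1,\dots,y_N)=(y_2,\dots,y_N,s^{-1}y_1s).$$
It preserves the domain and the integrand, and it preserves the measure because $X$ is unimodular. Its order is a power of $\ell$, since $\omega^N$ is conjugation by $s$.

If an $\omega$-orbit has size $m\le N$, then $s=(y_1\cdots y_m)^{N/m}$. The element $y_1\cdots y_m$ is then an $\ell$-element of order greater than $N/m$. Hence every orbit has size divisible by $\ell^{n-c}$.

A point with an orbit of size $m$ has a compact open $\omega^m$-stable neighbourhood $W$ such that $W,\omega W,\dots,\omega^{m-1}W$ are disjoint and the integrand is constant on $W$. Cover the support of the integrand by finitely many such unions, and remove from each union the preceding ones. All volumes lie in $\mathbb Z[1/p]$, so $\phi(g)\in\ell^{n-c}R$. As $n$ is arbitrary, $\phi(g)=0$. ∎

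We need one more piece of notation. Let $\nu$ be a unitary representation of a compact group $X$ whose restriction $\nu_0$ to an open normal subgroup $X_0$ is irreducible. Let $f\in e_{\nu_0}\mathcal H(X)$ be invariant under conjugation by $X_0$. For $g\in X/X_0$, the restriction $f1_g$ of $f$ to the coset $g$ acts on $\nu$ by a scalar $\hat f(g)$. By Schur orthogonality,
$$\|f1_g\|_2^2=|\hat f(g)|^2\,\|e_{\nu_0}\|_2^2,\qquad \hat f(1)=f(1)/e_{\nu_0}(1).\tag{6.3}$$

Let $e$ be a central idempotent of $\mathrm{Rep}^\theta_R(G)$, and put $\phi=e\,e_\rho$. This idempotent is central in $e_\rho\mathcal H(G)e_\rho$. It commutes with its adjoint, so it is self-adjoint, and
$$\|\phi\|_2^2=\phi(1).\tag{6.4}$$
By Lemma 6.3, the support of $\phi|_H$ maps into the set of $p$-elements of $H/K$. Likewise, the support of $b(e)$ maps into the set of $p$-elements of $\mathsf T$.

**Proposition 6.4.** *If $b(e)=0$, then $e=0$.*

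*Proof.* Fix $z\in\mathcal A_\theta$. The class function $\phi|_{H^+}$ acts by a scalar on the irreducible representation $\kappa\otimes\mathrm{St}$. By (5.1), this representation has non-zero $A_P$-invariants. By (6.2), $\phi\,e_{A_P}=0$, so the scalar is zero.

Define $\hat\phi$ using $\kappa$, and take traces. Lemma 5.1 gives
$$0=\sum_{g\in\mathsf H^+}\hat\phi(g)\,\mathrm{tr}\,\mathrm{St}(g)=\hat\phi(1)\dim\mathrm{St}.$$
So $\phi(1)=0$, and $\phi=0$ by (6.4). Thus $e\,e_{\rho_z}=0$ for all $z$, and $e=0$ by Theorem A. ∎

**Proposition 6.5.** *The idempotent $b=b(e)$ is supported on $C_\theta$.*

*Proof.* By Lemma 5.2, we must show that the support of $b$ centralises $\mathsf U_\alpha$ for all $z$ and all $\alpha\in\Phi_z$. After translating $z$ along $\ker\alpha$, we may assume that $\Phi_z=\{\pm\alpha\}$. Choose $P$ with $\mathsf U_P=\mathsf U_\alpha$.

Put $d=|\mathsf U_\alpha|$. The group $\mathsf T\mathsf H^+$ acts on the set $\Delta$ of the $d+1$ conjugates of $\mathsf U_\alpha$, and $\mathsf H^+$ is $2$-transitive. The elements $m(u)^{-1}m(v)$ act trivially on $\mathfrak a_M$, so they lie in $\mathsf T$. By (R1), the stabiliser of the two points $\mathsf U_{\pm\alpha}$ in $\mathsf T\mathsf H^+$ is therefore $\mathsf T$. By Lemma 5.1, $\mathsf T^+=\mathsf T\cap\mathsf H^+$ has order prime to $p$.

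Let $n(g)$ be the number of fixed points of $g$ on $\Delta$. For $t\in\mathsf T$, we have $n(t)=1+|C_{\mathsf U_\alpha}(t)|$. The representation $\mathrm{St}$ extends to $\mathsf T\mathsf H^+$ with character $n-1$. Its $\mathsf U_\alpha$-invariants form a line fixed pointwise by $\mathsf T$.

*An estimate on each coset.* Let $c=t\mathsf H^+$, where $t\in\mathsf T$ is a $p$-element. By Sylow's theorem in $\langle t\rangle\mathsf T^+$, the $p$-elements of $c\cap\mathsf T=t\mathsf T^+$ are conjugate under $\mathsf T^+$. Let $r$ be their number.

By uniqueness, $\kappa$ is invariant under $J$. It thus extends unitarily to the preimage of $\langle t\rangle\mathsf H^+$, the quotient by $H^+$ being cyclic. Use this extension to define $\hat\phi$, and use its action on $\rho_P$ to define $\hat b$.

The function $\phi1_c$ commutes with $H^+$, so it acts on $\kappa\otimes\mathrm{St}$ by a scalar $\beta$. We compute $\beta$ in two ways. Taking the trace gives $d\beta=\sum_{g\in c}\hat\phi(g)(n(g)-1)$. Restricting (6.2) to $c$ and applying it to the $A_P$-invariants gives $\beta=r\,\hat b(t)$. Hence
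$$\sum_{g\in c}\hat\phi(g)\,(n(g)-1)=d\,r\,\hat b(t).\tag{6.5}$$

Only $p$-elements contribute to this sum. Each of them has a fixed point, since $|\Delta|\equiv1\pmod p$. Counting ordered pairs of distinct fixed points, we get
$$\sum_{g\in c,\ g\text{ a }p\text{-element}}(n(g)-1)^2=(d+1)\,d\,r\,\frac{n(t)-1}{n(t)}.$$
The Cauchy–Schwarz inequality and (6.3) now yield
$$\frac{\|\phi1_c\|_2^2}{\|e_\rho\|_2^2}\ \ge\ \frac{d}{d+1}\cdot\frac{n(t)}{n(t)-1}\cdot\frac{\|b1_c\|_2^2}{\|e_\mu\|_2^2}.\tag{6.6}$$
The product of the first two factors on the right is at least $1$. It equals $1$ only if $n(t)=d+1$.

*Summing over the cosets.* For $c=\mathsf H^+$, equation (6.5) reads $\hat\phi(1)=\hat b(1)$. By (6.3) and (6.4),
$$\frac{\|\phi\|_2^2}{\|e_\rho\|_2^2}=\hat\phi(1)=\hat b(1)=\frac{\|b\|_2^2}{\|e_\mu\|_2^2}.$$
Sum (6.6) over the cosets that meet the support of $b$. The last equality forces $n(t)=d+1$ for every $t$ in the image of that support. Such an element centralises $\mathsf U_\alpha$. ∎

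### 6.3 Proof of Theorem B

Put $C=C_\theta$. By Lemma 3.1, the map $\tau\mapsto i_M(\tau)$ is a bijection from the irreducible representations of $C$ above $\mu$ to those of $CK$ above $\rho$.

Let $b$ be the sum of an $N_\theta$-orbit of blocks of $\theta$. For $z\in\mathcal A_\theta$, put
$$b_z=\sum_{\tau\text{ in }b}e_{i_M(\tau)}\in\mathcal H(CK).$$
Then $\sum_bb_z=e_\rho$, and ${}^nb_z=b_{nz}$ for $n\in N_\theta$. Evaluating on the irreducible representations of $CK$ gives
$$b_z\,e_{K\cap U_P}=b\,e_\rho\,e_{K\cap U_P}.\tag{6.7}$$
The right side takes values in $R$, and $b_z$ commutes with $\mathcal H(K)$. By (2.1), applied to $e_\rho e_{K\cap U_P}$, it follows that $b_z\in\mathcal H_R(G)$.

**Lemma 6.6.** *The idempotent $b_z$ is invariant under conjugation by $H$.*

*Proof.* It is invariant under $K$ and under $N_H(M)\subseteq N_\theta$. By Lemma 4.4, it remains to treat $a\in A_P$. By the definition of $C$, the element $a$ normalises $CK$. The representation ${}^ai_M(\tau)$ lies above $\rho$, and its $P$-invariants are $\tau$ by (3.1). It is therefore $i_M(\tau)$. ∎

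Put $\mathcal E_b=\{{}^gb_z:\ g\in G,\ z\in\mathcal A_\theta\}$.

**Lemma 6.7.** *If $b$ and $b'$ are the sums of two distinct orbits, then $\mathcal E_b\,\mathcal E_{b'}=0$.*

*Proof.* Suppose that $f={}^gb_z$ and $f'={}^{g'}b'_{z'}$ satisfy $ff'\neq0$. The standard pairs $(gz,{}^g\rho_z)$ and $(g'z',{}^{g'}\rho_{z'})$ are then linked. By Proposition 4.3 they have a common seed. After a simultaneous conjugation, we may assume that this seed is $\theta$.

The first pair now has the two seeds $\theta$ and ${}^g\theta$. By Lemma 4.4, $hg\in N_\theta$ for some $h$ in its stabiliser in $G_{gz}^c$. Then ${}^hf=b_{gz}$, and so $f=b_{gz}$ by Lemma 6.6. Likewise $f'=b'_{g'z'}$. We may thus assume that $g=g'=1$.

There are now $\tau$ in $b$ and $\tau'$ in $b'$ such that the representations $i_M(\tau)$ of $CG_{z,0+}$ and $i_M(\tau')$ of $CG_{z',0+}$ are linked. Choose $P$ with Levi factor $M$ such that $z'-z$ is non-negative on the roots of $U_P$. By (F3), Lemma 4.2 applies. It gives $\tau\simeq\tau'$, a contradiction. ∎

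*Proof of Theorem B.* Let $\theta$ run over representatives of the conjugacy classes of seeds, and let $b$ run over the orbit sums above. By Theorem A and Lemma 6.7, the sets $\mathcal E_b$ satisfy the hypotheses of Lemma 4.5. Hence $\mathrm{Rep}_R(G)$ is the product of the subcategories that they generate.

Let $e^b$ be the central idempotent of the factor generated by $\mathcal E_b$. Then $e^be_{\rho_z}=b_z$. By (6.7) and Proposition 6.2, $b(e^b)=b$. In particular $e^b\neq0$.

Let $e$ be a central idempotent with $e=e\,e^b$. By Propositions 6.2 and 6.5, $b(e)$ is an $N_\theta$-invariant idempotent of $e_\mu\mathcal H_R(C)$, and $b(e)=b(e)\,b$. Since $C\subseteq N_\theta$, it is central. As $b$ is the sum of a single orbit of blocks, $b(e)$ is $0$ or $b$. Proposition 6.4, applied to $e$ or to $e^b-e$, gives $e=0$ or $e=e^b$. So each factor is a block.

The indexing set is the set of conjugacy classes of pairs formed by a seed and one of its blocks. The criterion for an irreducible representation to lie in a given block follows from the definition of $\mathcal E_b$.

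Finally, suppose that $p\nmid[C:M_{o,0+}]$. By Lemma 6.3, every central idempotent of $e_\mu\mathcal H_R(C)$ is supported on $M_{o,0+}$. It is therefore $0$ or $e_\mu$. ∎

## 7. An application of Theorem B

We illustrate the parametrisation in depth zero; compare [DL22]. Suppose that $G$ is quasi-split, with no assumption on its ramification. Let $T$ be a minimal Levi subgroup, which is a torus. Let $T^c$ be its largest compact subgroup and $T_0$ its parahoric subgroup.

**Corollary 7.1.** *The depth-zero blocks of $\mathrm{Rep}_R(G)$ are in bijection with the characters of the Sylow $p$-subgroup of $T^c/T_0$.*

*Proof.* The depth-zero subcategory is $\mathrm{Rep}_R^\theta(G)$ for the seed $\theta=(T,o,1)$. Here $J_\theta=T^c$ and $N_\theta=N_G(T)$.

The maximal torus of the adjoint group corresponding to $T$ is induced, so its pro-$p$ elements have positive depth. Hence $C_\theta$ contains every pro-$p$ element of $T$. The group $N_G(T)$ is generated by $T$ and by representatives of the elements $m(u)$ of Lemma 5.2, for varying $z$. It therefore acts trivially on $C_\theta/T_{0+}$.

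By Lemma 6.3, the $R$-blocks of this finite abelian group correspond to the characters of its Sylow $p$-subgroup. Since $p\nmid[T_0:T_{0+}]$, that subgroup is isomorphic to the Sylow $p$-subgroup of $T^c/T_0$. ∎

For example, let $p=2$ and let $G$ be the norm-one torus of a ramified separable quadratic extension. Then $T^c/T_0$ has order $2$, so the trivial seed carries two blocks. The parameter $b$ in Theorem B therefore cannot be omitted.

## Bibliography

[AB08] P. Abramenko and K. S. Brown, *Buildings: theory and applications*, Grad. Texts in Math. 248, Springer, 2008.

[Ber84] J. Bernstein, Le « centre » de Bernstein (rédigé par P. Deligne), in *Représentations des groupes réductifs sur un corps local*, Hermann, 1984.

[BH96] C. J. Bushnell and G. Henniart, Local tame lifting for GL(N). I: Simple characters, *Publ. Math. IHÉS* 83 (1996).

[BHMR17] M. Bate, S. Herpel, B. Martin and G. Röhrle, Cocharacter-closure and the rational Hilbert–Mumford theorem, *Math. Z.* 287 (2017).

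[BT72] F. Bruhat and J. Tits, Groupes réductifs sur un corps local. I, *Publ. Math. IHÉS* 41 (1972).

[CMO19] T. Crisp, E. Meir and U. Onn, A variant of Harish-Chandra functors, *J. Inst. Math. Jussieu* 18 (2019).

[CR09] P.-E. Caprace and B. Rémy, Groups with a root group datum, *Innov. Incidence Geom.* 9 (2009).

[Cur66] C. W. Curtis, The Steinberg character of a finite group with a (B,N)-pair, *J. Algebra* 4 (1966).

[Dat09] J.-F. Dat, Finitude pour les représentations lisses de groupes $p$-adiques, *J. Inst. Math. Jussieu* 8 (2009).

[DF26] J.-F. Dat and J. Fintzen, Parametrization and reduction to depth zero of $\overline{\mathbb Z}[\frac1p]$-blocks of tame $p$-adic groups, arXiv:2602.12333.

[DL22] J.-F. Dat and T. Lanard, Depth zero representations over $\overline{\mathbb Z}[\frac1p]$, arXiv preprint, 2022.

[HKS72] C. Hering, W. M. Kantor and G. M. Seitz, Finite groups with a split BN-pair of rank 1. I, *J. Algebra* 20 (1972).

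[HKSS24] D. Helm, R. Kurinczuk, D. Skodlerack and S. Stevens, Block decompositions for $p$-adic classical groups and their inner forms, arXiv preprint, 2024.

[HL94] R. B. Howlett and G. I. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, *J. Algebra* 165 (1994).

[KP23] T. Kaletha and G. Prasad, *Bruhat–Tits theory: a new approach*, Cambridge University Press, 2023.

[KSS21] R. Kurinczuk, D. Skodlerack and S. Stevens, Endo-parameters for $p$-adic classical groups, *Invent. Math.* 223 (2021).

[MP94] A. Moy and G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, *Invent. Math.* 116 (1994).

[MP96] A. Moy and G. Prasad, Jacquet functors and unrefined minimal $K$-types, *Comment. Math. Helv.* 71 (1996).

[Ols77] G. I. Ol'shanskii, Classification of the irreducible representations of the automorphism groups of Bruhat–Tits trees, *Funct. Anal. Appl.* 11 (1977).

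[Pas77] D. S. Passman, *The algebraic structure of group rings*, Wiley, 1977.

[Ren10] D. Renard, *Représentations des groupes réductifs $p$-adiques*, Cours Spécialisés 17, Soc. Math. France, 2010.

[Sem23] L. Semal, PhD thesis, 2023, arXiv:2306.04310.

[Shu72] E. Shult, On a class of doubly transitive groups, *Illinois J. Math.* 16 (1972).
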